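\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Rationality of the centers of generic algebras with involution in degrees not divisible by sixteen}
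\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Is the center of a generic algebra with involution a rational function field? We prove that it is, in characteristic zero and for both orthogonal and symplectic involutions, whenever the degree is not divisible by $16$. The new cases are the degrees $4d$ and $8d$ with $d$ odd, where stable or retract rationality was known. In degree $8$, the proof uses a cubic hypersurface all of whose twisted forms have a rational double point.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero, let $n$ be even, and let $M_n$ be the space of $n\times n$ matrices. The groups $\PO_n=\OO_n/\mu_2$ and $\PSp_n=\Sp_n/\mu_2$ act on $m$-tuples of matrices by simultaneous conjugation. For $m\geq2$, the invariant fields
\[
    Z^{+}_{n,m}:=k(M_n^m)^{\PO_n}
    \qquad\text{and}\qquad
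    Z^{-}_{n,m}:=k(M_n^m)^{\PSp_n}
\]
are the centers of the \emph{generic algebras with involution} of degree $n$, of orthogonal and symplectic type respectively; see Procesi \cite{Pro76} and Rowen \cite{Row75}. The rationality problem for these algebras asks whether the two fields are purely transcendental over $k$. It is the counterpart, for Brauer classes of order two, of the rationality problem for the center of the generic division algebra. For the latter, see Formanek \cite{For79,For80} in degrees $3$ and $4$ and Belmans \cite{Bel26} in degree $5$.

Berele and Saltman \cite{BS88} described $Z^\pm_{n,m}$ as function fields of Severi--Brauer varieties and studied them in small degrees. The general results depend on the largest power of $2$ dividing $n$. Saltman \cite{Sal02} proved rationality when this power is $2$, as well as for orthogonal involutions of odd degree, and he proved stable rationality when it is $4$. When it is $8$, Saltman and Tignol \cite{ST02} proved retract rationality. To our knowledge, the strongest statement available in degree $8$ is stable rationality, for which we refer to Beneish \cite{Ben05}.

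Are these fields rational without any added variables? Our main result says that they are in all of the above degrees.

\begin{thm}[= Theorem~\ref{thm:main}]
\label{thm:intro}
Let $n$ be an even integer not divisible by $16$, and let $m\geq2$. Then $Z^+_{n,m}$ and $Z^-_{n,m}$ are purely transcendental over $k$.
\end{thm}

The case $n\equiv2\pmod 4$ is Saltman's theorem, and we include it only because the proof covers it. By the no-name lemma, the statement extends to other representations.

\begin{cor}
Let $n$ be as above and let $G$ be $\PO_n$ or $\PSp_n$. Then $k(V)^G$ is purely transcendental over $k$ for every representation $V$ of $G$ containing $M_n\oplus M_n$.
\end{cor}

What makes degree $8$ accessible? The traceless self-adjoint elements $x$ of a degree $8$ algebra with symplectic involution form a space of dimension $27$, in which the equation $\tr(x^3)=0$ defines a cubic hypersurface. This cubic always has a rational double point, and so it is rational. Its general point also determines a splitting of the underlying symplectic space into two halves. Together, these facts reduce the problem to a single variety $\Sigma_0$ of dimension $23$, a Severi--Brauer fibration built from a generic product of two quaternion algebras.

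\begin{thm}[= Theorem~\ref{thm:eight}]
The field $Z^-_{8,2}$ is purely transcendental of degree $69$ over $k(\Sigma_0)$, and $\Sigma_0\times\bA^{15}$ is rational.
\end{thm}

The second assertion comes from grouping the factors of $k^2\otimes k^2\otimes k^2\otimes k^2$ into pairs in two different ways. None of the earlier rationality results on $Z^\pm_{n,m}$ is used. We obtain no rationality statement when $16$ divides $n$.

Section~\ref{sect:quotients} collects the tools for comparing quotients by different groups, reduces Theorem~\ref{thm:intro} to symplectic involutions of degrees $2$, $4$ and $8$, and settles the first two degrees. Section~\ref{sect:eight} treats degree $8$. All varieties are geometrically integral, and $\sim$ denotes birational equivalence over the ground field. The symbol $X/G$ stands for any variety with function field $k(X)^G$.

\section{Quotients of matrices with involution}
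\label{sect:quotients}

This section reduces the main theorem to one case. Since we want rationality rather than stable rationality, we keep count of the variables used at each step. We write
\[
    X_{n,m}:=M_n^m/\PSp_n .
\]

\subsection{Twisted forms and change of group}

Let $G$ be a linear algebraic group acting generically freely on a variety $X$, and let $K=k(X)^G$. The generic fiber of $X\dashrightarrow X/G$ is a $G$-torsor $\tau$ over $K$. For a quasi-projective $G$-variety $Y$, the generic fiber of
\[
    (X\times Y)/G\dashrightarrow X/G
\]
is birational to the twist ${}^\tau Y$. If $Y$ is a representation, then ${}^\tau Y$ is a $K$-vector space, which gives the \emph{no-name lemma}
\begin{equation}
\label{eqn:noname}
    (X\times Y)/G\sim X/G\times\bA^{\dim Y}.
\end{equation}
The same holds for any equivariant vector bundle over $X$. See \cite{CTS07} for these facts. All groups to which we apply \eqref{eqn:noname} are reductive, so their subrepresentations are direct summands. We need two standard consequences.

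\begin{lemma}
\label{lemma:change}
Let $V$ be a generically free representation of a connected group $G$, with generic torsor $\tau$. Let $H\subseteq G$ be a closed subgroup and $U$ a representation of $H$. If the twist by $\tau$ of $G\times^HU$ is rational over $k(V)^G$, then
\[
    V/G\times\bA^e\sim(V\oplus U)/H,
    \qquad e=\dim G-\dim H+\dim U.
\]
\end{lemma}

\begin{proof}
Both sides are birational to $\bigl(V\times(G\times^HU)\bigr)/G$. For the left side, project to $V/G$. For the right side, use $V\times(G\times^HU)\cong G\times^H(V\oplus U)$.
\end{proof}

\begin{lemma}
\label{lemma:cone}
Let $W\neq0$ be a representation of $H$ on which a central subgroup $\mu_2$ acts by $\pm1$, and let $H/\mu_2$ act generically freely on $X$. Then $H$ acts generically freely on $X\times W$, and
\[
    (X\times W)/H\sim\bigl(X\times\bP(W)\bigr)/(H/\mu_2)\times\bA^1 .
\]
\end{lemma}

\begin{proof}
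The first assertion is clear. The quotient $(W\setminus\{0\})/\mu_2$ is open in the total space of the line bundle $\mathcal O(-2)$ on $\bP(W)$. This bundle is equivariant for $H/\mu_2$, so the no-name lemma applies.
\end{proof}

The group $\PGL_n$ acts generically freely on $M_n^2$, and hence so do its subgroups. For the symplectic group, one matrix is usually enough, and the second matrix then supplies the variables that we will spend.

\begin{lemma}
\label{lemma:free}
For $n\geq4$, the group $\PSp_n$ acts generically freely on $M_n$. In particular,
\[
    X_{n,2}\sim M_n/\PSp_n\times\bA^{n^2}.
\]
\end{lemma}

\begin{proof}
Taking skew-adjoint and self-adjoint parts gives $M_n\cong\mathfrak{sp}_n\oplus\bigwedge^2k^n$. The stabilizer in $\PSp_n$ of a general element of $\mathfrak{sp}_n$ is a maximal torus. Its weights on $\bigwedge^2k^n$ include all $\pm\varepsilon_i\pm\varepsilon_j$ with $i\neq j$. For $n\geq4$, these generate the root lattice, which is the character group of the torus. Thus the torus acts faithfully, and hence generically freely, on $\bigwedge^2k^n$. The last formula is \eqref{eqn:noname}.
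\end{proof}

\subsection{Reduction to a power of two}

We first dispose of orthogonal involutions, using the Severi--Brauer description of \cite{BS88}.

\begin{prop}
\label{prop:orthogonal}
For $n$ even and $m\geq2$, we have $M_n^m/\PO_n\sim X_{n,m}\times\bA^n$.
\end{prop}

\begin{proof}
The homogeneous spaces $\PGL_n/\PO_n$ and $\PGL_n/\PSp_n$ are open in the projective spaces $P^+$ and $P^-$ of symmetric and of alternating bilinear forms on $k^n$. Let $\tau$ be the generic $\PGL_n$-torsor of $M_n^m$. Then $Z^\pm_{n,m}$ is the function field of the Severi--Brauer variety ${}^\tau P^\pm$.

Both ${}^\tau P^+$ and ${}^\tau P^-$ are twisted linear subvarieties of the twisted projective space of all bilinear forms. The minimal twisted linear subvarieties of a Severi--Brauer variety are isomorphic to each other, and the variety is birational to the product of any one of them with a projective space \cite[Lemma~6]{Kol25}. As $\dim P^+-\dim P^-=n$, the result follows.
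\end{proof}

Next we remove the odd part of the degree. For the treatment of the odd part at the level of stable and retract rationality, compare \cite{Sal02,ST02}.

\begin{prop}
\label{prop:odd}
Let $n=cd$, where $c\geq2$ is a power of $2$ and $d$ is odd. For every $m\geq2$, there is an $r\geq0$ such that $X_{n,m}\sim X_{c,2}\times\bA^r$.
\end{prop}

\begin{proof}
By \eqref{eqn:noname}, we may assume $m=2$ and $d\geq3$. Write $k^n=V_1\perp\dots\perp V_d$ as an orthogonal sum of symplectic spaces of dimension $c$, and put
\[
    G=\PSp_n,\qquad H=\bigl(\Sp(V_1)\times\dots\times\Sp(V_d)\bigr)/\mu_2 .
\]
The space $G/H$ parametrizes ordered decompositions of this kind. Taking partial sums identifies it with an open subset of the variety of flags in $k^n$ with dimensions $c,2c,\dots,n-c$.

Twisting $M_n$ by a $G$-torsor gives a central simple algebra $A$ with an involution of the first kind. Its exponent divides $2$, so its index is a power of $2$, and therefore divides $c$. The twisted flag variety parametrizes flags of right ideals of $A$ whose reduced dimensions are multiples of $c$, so it has a rational point. A projective homogeneous variety under a connected reductive group is rational as soon as it has a rational point, since it then contains a big cell \cite{BT65}. Now $e=\dim G/H=n(n-c)/2$ is at most $n^2$, so Lemma~\ref{lemma:free} and Lemma~\ref{lemma:change} with $U=0$ give
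\[
    X_{n,2}\sim M_n/H\times\bA^{n^2-e}.
\]

As a representation of $H$, the space $M_n$ contains
\[
    R=\End(V_1)\oplus\End(V_2)\oplus\bigoplus_{i=2}^d\Hom(V_1,V_i).
\]
Let $\omega$ be the symplectic form. On the open subset of $R$ where all the $g_i$ are invertible, consider the map
\[
    (x,y,g_2,\dots,g_d)\longmapsto
    \bigl(x,\ g_2^{-1}yg_2,\ g_2^*\omega,\dots,g_d^*\omega\bigr)
\]
to $\End(V_1)^2\oplus(\bigwedge^2V_1^*)^{d-1}$. Its image is open. The form $g_i^*\omega$ determines $g_i$ up to a unique element of $\Sp(V_i)$, and $y$ is recovered once $g_2$ is chosen. Hence the map is a torsor over its image under the normal subgroup $\prod_{i\geq2}\Sp(V_i)$ of $H$. The quotient group $\PSp(V_1)$ acts linearly on the target, and generically freely on $\End(V_1)^2$.

It follows that $H$ acts generically freely on $R$. By \eqref{eqn:noname}, first $R/H$ and then $M_n/H$ is birational to the product of $X_{c,2}$ with an affine space.
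\end{proof}

\subsection{The degrees two and four}
\label{subsect:small}

Let $U\subseteq M_4$ be the space of traceless matrices that are self-adjoint for the symplectic form. It has dimension $5$, and $u^2=q(u)\cdot1$ for a nondegenerate quadratic form $q$ on $U$. Conjugation identifies $\PSp_4$ with $\SO(U,q)$. In the same way, squaring defines a quadratic form on $\mathfrak{sl}_2$, and $\PGL_2\cong\SO(\mathfrak{sl}_2)$; see \cite[\S15]{KMRT98}.

When a subgroup $\Gamma\subseteq\PGL_n$ acts generically freely on $Y$, we call the twist of $M_n$ by the generic torsor the \emph{algebra of $Y$}. It is the central simple $k(Y)^\Gamma$-algebra of equivariant rational maps $Y\dashrightarrow M_n$.

\begin{lemma}
\label{lemma:gram}
The following actions are generically free, and in each case the listed generators are algebraically independent.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For $\PGL_2$ acting on $\mathfrak{sl}_2^2$, the invariant field is $k(a_1,a_2,t)$, and the algebra is the quaternion algebra $(a_1,a_2)$.
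\item For $\PSp_4$ acting on $U^4$, the invariant field is $k(a_1,\dots,a_4,t_1,\dots,t_6)$, and the algebra is $(a_1,a_2)\otimes(a_3,a_4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, a group $\SO_{s+1}$ acts on $s$ vectors $u_1,\dots,u_s$. By Witt's theorem, two tuples with the same invertible Gram matrix are related by exactly two isometries, and exactly one of these has determinant $1$. So the action is generically free, and the entries of the Gram matrix freely generate the invariant field.

The Gram--Schmidt process produces pairwise orthogonal vectors
\[
    v_i=u_i+\sum_{j<i}t_{ij}u_j .
\]
The invariants $c_i=v_i^2$ and $t_{ij}$ are another set of free generators, and the $v_i$ are pairwise anticommuting elements of the algebra. This proves (1), with $a_i=c_i$.

In case (2), the elements $v_1v_2v_3$ and $v_1v_2v_4$ anticommute with each other and commute with $v_1$ and $v_2$. Their squares are $a_3=-c_1c_2c_3$ and $a_4=-c_1c_2c_4$. With $a_1=c_1$ and $a_2=c_2$, we obtain an embedding of $(a_1,a_2)\otimes(a_3,a_4)$ into the algebra, which is an isomorphism by dimension. Finally, $k(a_1,\dots,a_4)=k(c_1,\dots,c_4)$.
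\end{proof}

\begin{cor}
\label{cor:small}
The varieties $X_{2,2}$ and $X_{4,2}$ are rational.
\end{cor}

\begin{proof}
We have $\PSp_2=\PGL_2$ and $M_2^2=\mathfrak{sl}_2^2\oplus k^2$, which settles the first case. For the second, Lemma~\ref{lemma:free} and \eqref{eqn:noname} give
\[
    X_{4,2}\sim M_4/\PSp_4\times\bA^{16}\sim(M_4\oplus U^3)/\PSp_4\times\bA^1 .
\]
Since $M_4\oplus U^3$ contains $U^4$, we conclude by Lemma~\ref{lemma:gram} and \eqref{eqn:noname}.
\end{proof}

\section{Rationality in degree eight}
\label{sect:eight}

We now treat $X_{8,2}$. We first use a cubic hypersurface to replace $\PSp_8$ by a smaller group. We then identify the new quotient with a Severi--Brauer fibration, and finally show that this fibration becomes rational after adding fewer variables than we have left.

\subsection{A cubic hypersurface with a rational double point}

Let $G=\PSp_8$, and let $J\subseteq M_8$ be the space of traceless self-adjoint matrices. This is the absolutely irreducible summand of dimension $27$ in $\bigwedge^2k^8$. Define
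\[
    C:=\{x\in J:\tr(x^3)=0\}.
\]
The cubic form is nonzero, as one sees on a diagonal element with eigenvalues $1,1,1,-3$, each repeated twice.

Write $k^8=V_1\perp V_2$ with $V_1=V_2=k^4$. The stabilizer in $G$ of the unordered pair $\{V_1,V_2\}$ is
\[
    H=\bigl((\Sp_4\times\Sp_4)\rtimes\fS_2\bigr)/\mu_2 .
\]
It preserves the subspace $\widetilde U=U\oplus U\subseteq J$ of block diagonal matrices with traceless blocks.

\begin{prop}
\label{prop:cubic}
For every field $K\supseteq k$ and every $G$-torsor $\tau$ over $K$, the twist by $\tau$ of $G\times^H\widetilde U$ is a rational $K$-variety of dimension $26$.
\end{prop}

We begin with the geometry of $C$.

\begin{lemma}
\label{lemma:geometry}
The hypersurface $C$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item It is geometrically integral, and $\tr(x^3)$ is not invariant under translation by any nonzero vector.
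\item The map $G\times^H\widetilde U\to J$, $(g,x)\mapsto gxg^{-1}$, is birational onto $C$.
\item For every point $x$ of $C$, the element $x^\flat:=x^2-\frac18\tr(x^2)$ of $J$ has scalar square.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed. A reducible cubic form has a linear factor. Since $G$ is connected, such a factor would define an invariant hyperplane in $J$, which is impossible. The translations preserving $\tr(x^3)$ form a proper invariant subspace of $J$, which is therefore zero. This proves (1).

For $x=(u_1,u_2)\in\widetilde U$, the matrix $x^2$ acts on $V_i$ as the scalar $q(u_i)$. Hence $x^3=(q(u_1)u_1,\,q(u_2)u_2)$ is traceless, and the map in (2) takes values in $C$. When $q(u_1)\neq q(u_2)$, the unordered pair $\{gV_1,gV_2\}$ consists of the eigenspaces of the square of $gxg^{-1}$. So the map is injective on a dense open subset. Its source has dimension $36-20+10=26=\dim C$, which proves (2).

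For the same $x$, the matrix $x^\flat$ acts on the two blocks as $\pm\frac12(q(u_1)-q(u_2))$, so its square is scalar. This is a closed $G$-invariant condition, and (3) follows from (2).
\end{proof}

The torsor $\tau$ corresponds to a central simple $K$-algebra $A$ of degree $8$ with a symplectic involution. The space ${}^\tau J$ consists of its symmetric elements of reduced trace zero. We continue to write $\tr$ for the reduced trace.

The next lemma goes back to Rowen \cite{Row78}; see also Becher, Grenier-Boley and Tignol \cite{BGT18} for the approach through cubic forms. We include a proof based on Merkurjev's theorem \cite{Mer81}, which states that every algebra of exponent $2$ is Brauer equivalent to a tensor product of quaternion algebras.

\begin{lemma}
\label{lemma:point}
There is a nonzero element $y\in{}^\tau J$ with $y^2\in K$.
\end{lemma}

\begin{proof}
By Merkurjev's theorem, $A$ splits over a tower of quadratic extensions of $K$. Over the top field, the algebra with involution is the standard one, so the form $\tr(x^3)$ has a nontrivial zero there.

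A cubic form with a nontrivial zero over a quadratic extension also has one over the base field. Indeed, if the corresponding projective point is not rational, then the line joining it to its conjugate is rational. This line either lies on the cubic or meets it in a third point, which is rational.

Descending the tower, we find $0\neq x\in{}^\tau J$ with $\tr(x^3)=0$. If $x^\flat=0$, take $y=x$. Otherwise take $y=x^\flat$ and apply Lemma~\ref{lemma:geometry}(3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cubic}]
The birational map of Lemma~\ref{lemma:geometry}(2) is equivariant, so it is enough to prove that ${}^\tau C$ is rational. Take $y$ as in Lemma~\ref{lemma:point} and write ${}^\tau J=Ky\oplus J'$. Since $y^2$ is scalar, we have $\tr(y^3)=0$ and $\tr(y^2z)=0$ for $z\in J'$. Therefore
\[
    \tr\bigl((\lambda y+z)^3\bigr)=3\lambda\tr(yz^2)+\tr(z^3).
\]
By Lemma~\ref{lemma:geometry}(1), this form is irreducible and depends on $\lambda$. Solving for $\lambda$ shows that the projection ${}^\tau C\to J'\cong\bA^{26}_K$ is birational.
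\end{proof}

\subsection{Passing to a Severi--Brauer fibration}

Let $F=k(B)$ be the function field of a variety, and let $D$ be a central simple $F$-algebra of degree $4$. Over the generic point of $B\times B$, the external tensor product $D\boxtimes D$ defines a Severi--Brauer variety of dimension $15$. Exchanging the two tensor factors gives an involution of this variety which covers the exchange of the two copies of $B$. We denote by $\Sigma(F,D)$ a $k$-variety birational to the quotient. Two properties follow from the definition.

First, \eqref{eqn:noname} for the group $\fS_2$ shows that, if $F'=F(t_1,\dots,t_r)$ is purely transcendental over $F$, then
\begin{equation}
\label{eqn:extension}
    \Sigma(F',D\otimes_FF')\sim\Sigma(F,D)\times\bA^{2r}.
\end{equation}
Second, let $\Gamma\subseteq\PGL_4$ act generically freely on $Y$, where $\dim Y/\Gamma>0$, and let $D$ be the algebra of $Y$ over $F=k(Y)^\Gamma$. Then $\Gamma^2\rtimes\fS_2$ acts generically freely on $Y\times Y$, and taking the quotient by $\Gamma^2$ first gives
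\begin{equation}
\label{eqn:wreath}
    \bigl(Y\times Y\times\bP(k^4\otimes k^4)\bigr)/(\Gamma^2\rtimes\fS_2)\sim\Sigma(F,D).
\end{equation}
Here $\fS_2$ exchanges both the copies of $Y$ and the copies of $k^4$. The right side depends only on the pair $(F,D)$, so different groups $\Gamma$ can lead to the same variety. We define
\[
    \Sigma_0:=\Sigma\bigl(k(a_1,a_2,a_3,a_4),\ (a_1,a_2)\otimes(a_3,a_4)\bigr),
\]
which has dimension $8+15=23$.

\begin{thm}
\label{thm:eight}
We have $X_{8,2}\sim\Sigma_0\times\bA^{69}$, and $\Sigma_0\times\bA^{15}$ is rational.
\end{thm}

\begin{proof}[Proof of the first assertion]
We apply Lemma~\ref{lemma:free}, then Lemma~\ref{lemma:change} together with Proposition~\ref{prop:cubic}, and then \eqref{eqn:noname}. This gives
\begin{equation}
\label{eqn:chain}
\begin{aligned}
    X_{8,2}&\sim M_8/G\times\bA^{64}\\
    &\sim(M_8\oplus\widetilde U)/H\times\bA^{38}\\
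    &\sim(M_8\oplus\widetilde U^3)/H\times\bA^{18}.
\end{aligned}
\end{equation}

The space of self-adjoint matrices in $M_8$ is isomorphic to $\bigwedge^2(V_1\oplus V_2)$. It contains $\widetilde U\oplus W$, where $W=V_1\otimes V_2$. The class of $(1,-1)$ is central in $H$, acts trivially on $\widetilde U$, and acts as $-1$ on $W$. The quotient of $H$ by this element is $\PSp_4^2\rtimes\fS_2$. The generator of $\fS_2$ acts on $W$ as minus the exchange of factors, so it acts on $\bP(W)$ as in \eqref{eqn:wreath}.

We use \eqref{eqn:wreath} with $\Gamma=\PSp_4$ and $Y=U^4$, so that $Y\times Y=\widetilde U^4$. By Lemma~\ref{lemma:cone}, the group $H$ acts generically freely on $\widetilde U^4\oplus W$. By that lemma, Lemma~\ref{lemma:gram}(2) and \eqref{eqn:extension},
\[
    (\widetilde U^4\oplus W)/H\sim\Sigma_0\times\bA^{12}\times\bA^1 .
\]
Finally, $\widetilde U^4\oplus W$ is a subrepresentation of $M_8\oplus\widetilde U^3$ of codimension $94-56=38$. The assertion now follows from \eqref{eqn:noname} and \eqref{eqn:chain}, since $13+38+18=69$.
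\end{proof}

\subsection{A second description of the fibration}

To prove the rest of Theorem~\ref{thm:eight}, we realize $\Sigma_0$ with $\PGL_2\times\PGL_2$ in place of $\PSp_4$. This leads to the following quotient.

Let $E$ be a nondegenerate quadratic space of dimension $4$, and let $S$ be the $10$-dimensional space of its self-adjoint endomorphisms. Put
\[
    \Delta:=\{(u,w)\in S\times\Gm:\det u=w^2\}.
\]
The group $\PO(E)$ acts on $S$ and on $\Delta$ by conjugation, leaving $w$ fixed.

\begin{lemma}
\label{lemma:pairs}
The action of $\PO(E)$ on $\Delta\times S$ is generically free, and the quotient is rational.
\end{lemma}

\begin{proof}
Choose an orthogonal basis of $E$, and let $N\subseteq\PO(E)$ be the stabilizer of the set of four coordinate lines. There is an exact sequence of algebraic groups
\[
    1\to N_0\to N\to\fS_4\to1,\qquad N_0=\mu_2^4/\mu_2 .
\]
Over the algebraic closure, a general $u\in S$ is conjugate to a diagonal matrix with distinct entries, and any element conjugating one such matrix to another lies in $N$. Therefore
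\[
    (\Delta\times S)/\PO(E)\sim(\Delta_0\times S)/N,
    \qquad
    \Delta_0=\{u_1u_2u_3u_4=w^2\}\subseteq\Gm^5,
\]
and the two actions have the same general stabilizer.

The group $N$ acts on $\Delta_0$ through the permutation action of $\fS_4$, which is generically free. The quotient $\Delta_0/\fS_4$ is rational, because its function field is generated by $w$ and the first three elementary symmetric functions of the $u_i$.

Let $S'=\bigoplus_{i<j}S_{ij}\subseteq S$ be the subspace with zero diagonal, where $S_{ij}$ is the line supported in positions $(i,j)$ and $(j,i)$. The group $N_0$ acts faithfully on $S'$, so $N$ acts generically freely on $\Delta_0\times S'$. This proves the first assertion. By \eqref{eqn:noname}, it remains to prove that $(\Delta_0\times S')/N$ is rational.

The torus $T=\Gm^4/\mu_2$ of diagonal matrices modulo $\pm1$ acts on $S'$ by $s\mapsto tst$, that is, by $s_{ij}\mapsto t_it_js_{ij}$. This action extends that of $N_0$ and is normalized by $N$. It is free on the open set $S^\circ\cong\Gm^6$ where all the $s_{ij}$ are nonzero. The quotient map is
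\[
    \pi\colon S^\circ\to\bP^2,\qquad
    s\mapsto(s_{12}s_{34}:s_{13}s_{24}:s_{14}s_{23}).
\]
Indeed, $\pi$ is a homomorphism onto a torus of dimension $2$, and its kernel is connected of dimension $4$ and contains $T$.

Intrinsically, the target of $\pi$ is $\bP(R)$, where
\[
    R=(S_{12}\otimes S_{34})\oplus(S_{13}\otimes S_{24})\oplus(S_{14}\otimes S_{23})
    \subseteq\operatorname{Sym}^2S'.
\]
The determinant is a character of $\PO(E)$, and $N_0$ acts on $R$ through this character. Hence $R\otimes\det$ is a representation of $\fS_4$, and
\[
    \bigl(\Delta_0\times\bP(R)\bigr)/\fS_4\sim\Delta_0/\fS_4\times\bP^2
\]
is rational. Squaring identifies $T/N_0$ with $\Gm^4$, on which $\fS_4$ acts by permutations. Thus the generic fiber of
\[
    (\Delta_0\times S^\circ)/N\dashrightarrow\bigl(\Delta_0\times\bP(R)\bigr)/\fS_4
\]
is a torsor under the multiplicative group of a quartic \'etale algebra. By Hilbert's Theorem~90, this torsor is trivial, and so it is rational.
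\end{proof}

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:eight}]
Let $\Gamma=\PGL_2\times\PGL_2$, embedded in $\PGL_4$ by the tensor product, and let $Y=\mathfrak{sl}_2^2\oplus\mathfrak{sl}_2^2$, with one factor of $\Gamma$ acting on each summand. By Lemma~\ref{lemma:gram}(1), the algebra of $Y$ is $(a_1,a_2)\otimes(a_3,a_4)$ over a field $k(a_1,\dots,a_4,t,t')$. So \eqref{eqn:extension} and \eqref{eqn:wreath} give
\[
    \Sigma_0\times\bA^4\sim
    \Bigl(Y^2\times\bP\bigl((k^2\otimes k^2)\otimes(k^2\otimes k^2)\bigr)\Bigr)\big/(\Gamma^2\rtimes\fS_2).
\]
The generator of $\fS_2$ exchanges the first copy of $k^2$ with the third, and the second with the fourth.

We now group the first copy with the third and the second with the fourth. The tensor product becomes $E\otimes E$, where $E=k^2\otimes k^2$ carries the tensor product of the two symplectic forms. We have $\SO(E)=(\SL_2\times\SL_2)/\mu_2$, and the exchange of the two factors of $E$ is an isometry of determinant $-1$. Consequently,
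\[
    \Gamma^2\rtimes\fS_2\cong\{(\gamma_1,\gamma_2)\in\PO(E)^2:\det\gamma_1=\det\gamma_2\}.
\]
This group has the central double cover
\[
    H'=\{(\gamma_1,\gamma_2)\in\OO(E)^2:\det\gamma_1=\det\gamma_2\}\big/\langle(-1,-1)\rangle,
\]
which acts on $E\otimes E\cong\End(E)$ by $g\mapsto\gamma_1g\gamma_2^{-1}$. Let $H'$ act on $S$ through conjugation by $\gamma_1$. Lemma~\ref{lemma:cone} adds one variable and \eqref{eqn:noname} adds ten more, so
\begin{equation}
\label{eqn:second}
    \Sigma_0\times\bA^{15}\sim\bigl(Y^2\oplus\End(E)\oplus S\bigr)/H'.
\end{equation}

The first projection $H'\to\PO(E)$ is surjective, with kernel $\{1\}\times\SO(E)$. Writing $g^*$ for the adjoint of $g$, the map
\[
    \GL(E)\to\Delta,\qquad g\mapsto(gg^*,\det g)
\]
is a torsor under this kernel. It is equivariant for the action of $\PO(E)$ defined above, because the condition $\det\gamma_1=\det\gamma_2$ makes $\det g$ invariant. By Lemma~\ref{lemma:pairs}, the group $H'$ acts generically freely on $\End(E)\oplus S$, and the quotient
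\[
    \bigl(\End(E)\oplus S\bigr)/H'\sim(\Delta\times S)/\PO(E)
\]
is rational. By \eqref{eqn:noname}, the right side of \eqref{eqn:second} is rational as well.
\end{proof}

All the pieces of the main theorem are now in place.

\begin{thm}
\label{thm:main}
Let $n$ be an even integer not divisible by $16$, and let $m\geq2$. Then $M_n^m/\PSp_n$ and $M_n^m/\PO_n$ are rational over $k$.
\end{thm}

\begin{proof}
Write $n=cd$ with $c\in\{2,4,8\}$ and $d$ odd. The variety $X_{c,2}$ is rational by Corollary~\ref{cor:small} if $c\leq4$, and by Theorem~\ref{thm:eight} if $c=8$, since $69\geq15$. Proposition~\ref{prop:odd} gives the symplectic case, and Proposition~\ref{prop:orthogonal} then gives the orthogonal case.
\end{proof}

\begin{rmk}
Propositions~\ref{prop:orthogonal} and \ref{prop:odd} hold for every even $n$. The degrees not covered by Theorem~\ref{thm:main} would therefore follow from the rationality of $X_{c,2}$ for the powers of two $c\geq16$. We leave these cases open: our argument depends on the fact that one cubic equation forces the four eigenvalues of an element of $J$ into opposite pairs, and this is special to degree $8$.
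\end{rmk}

\end{document}
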